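\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SO}{\operatorname{SO}}
\newcommand{\UU}{\operatorname{U}}\newcommand{\GSO}{\operatorname{GSO}}
\newcommand{\GSpin}{\operatorname{GSpin}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\IC}{\operatorname{IC}}\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\VV}{\mathbb V}\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\cW}{\mathcal W}\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
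\newcommand{\bG}{\mathbf G}\newcommand{\bP}{\mathbf P}\newcommand{\sW}{\mathsf W}
\newcommand{\pH}{{}^p\!H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Branching laws and Ext-multiplicities]{Branching Laws and Ext-Multiplicities\\ for Real Unitary and Orthogonal Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the pairs $(\UU(p+1,q),\UU(p,q))$ and $(\SO(p+1,q),\SO(p,q))$ we determine, in every degree, the Ext groups over the smaller group between two arbitrary irreducible Harish-Chandra modules. Their dimensions are multiplicities in the weight filtration of one explicit complex on the space of Langlands parameters. In particular we obtain the quotient branching law for all irreducible representations of real unitary groups.

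The proof passes through split general Spin groups, for which we identify the branching functor itself with its predicted Langlands dual.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $\pi$ is an irreducible representation of a reductive group over a local field and that $\tau$ is one of a reductive subgroup $H$. The dimension of $\Hom_H(\pi,\tau)$ is at most one for the classical pairs of corank one, by Aizenbud, Gourevitch, Rallis and Schiffmann \cite{AGRS}, Waldspurger \cite{Wa} and Sun and Zhu \cite{SZ}. Emory and Takeda \cite{ET} proved the same for general Spin groups. What remains is to decide when this dimension is nonzero. More generally, following Prasad \cite{Pr}, one wants all the groups
\[
\Ext^j_H(\pi,\tau),\qquad j\ge0.
\]

For generic Langlands parameters, degree zero is governed by the conjecture of Gan, Gross and Prasad \cite{GGP}. Over $\R$ it is a theorem, by work of Beuzart-Plessis, He and Xue for unitary groups and of Luo and Chen for orthogonal groups; see \cite{BP, Xue, Ch}. Parameters of Arthur type are the subject of \cite{GGP2, CCW}. Arbitrary irreducible representations were treated by Chan \cite{Chan} for $p$-adic general linear groups, and Kobayashi and Speh \cite{KS1} studied $\operatorname{O}(n+1,1)\supset\operatorname{O}(n,1)$ in depth. In this paper we treat all irreducible representations, all signatures and all degrees for the real unitary and special orthogonal groups.

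Let us describe the objects in the answer. Let $W\neq0$ be a Hermitian or real quadratic space of signature $(p,q)$, and let $V$ be obtained from it by adding a positive vector $e$. Write $G(V)$ for $\UU(V)$ or $\SO(V)$, and put
\[
G=G(V)\times G(W),\qquad H=G(W)\ \text{embedded diagonally}.
\]
The $L$-group of $G$ has a natural symplectic representation $M$ \cite{GGP}. It is the tensor product of the standard representations, induced from $\hat G$ in the unitary case.

Let $\varphi$ be a Langlands parameter of $G$. Following Adams, Barbasch and Vogan \cite{ABV}, write $\varphi(z)=z^\lambda\bar z^{\lambda'}$ on $\C^\times$ and put $y=\exp(\pi i\lambda)\varphi(j)$, where $j$ is the usual element of the Weil group. Then $y^2=\gamma:=\exp(2\pi i\lambda)$. Let $\hat G_\gamma$ be the connected centralizer of $\gamma$, let $Q\subseteq\hat G_\gamma$ be the parabolic subgroup on which $\lambda\geq0$, and let $Y$ be the $\hat G_\gamma$-conjugacy class of $y$. The parameter $\varphi$ corresponds to the $Q$-orbit $O\subseteq Y$ of $y$. Equivariant local systems on $O$ are representations of the component group $S_\varphi$.

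The $(-1)$-eigenspace of $\gamma$ in $M$ contains the Lagrangian subspaces
\[
L_\lambda=\bigoplus_{a\in\frac12+\Z,\ a>0}M^{\lambda=a},\qquad L_z=M^{z=i}\quad(z\in Y).
\]
Put $c(z)=\dim L_z\cap L_\lambda$. Comparing with the Gamma factors, one sees that $c(y)$ is the order of the pole of $L(s,\varphi,M)$ at $s=\frac12$. To a pair of Lagrangians is attached a complex of mixed Hodge modules, the \emph{Weil sheaf} (Section \ref{s:weil}). We thus get a complex $\cW$ on $Y$ whose stalk at $z$ is a line in degree $c(z)$. Call $\cL_\varphi$ the local system that it defines on $O$.

For a semisimple perverse sheaf $\mathcal F$, let $\mathcal F_O$ be the local system whose intersection complex is the part of $\mathcal F$ with support exactly $\overline O$. We define
\[
N_j(\varphi)=\cL_\varphi^{-1}\otimes\bigoplus_k\big(\gr^W_{k-j}\pH^k(\cW)\big)_O .
\]
The definition of $\cW$ involves a square root of a line bundle, whose effect cancels here. So $N_j(\varphi)$ is a representation of $S_\varphi$. It can be computed on a slice to $O$.

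Let $\chi_\varphi$ be the character of $S_\varphi$ defined in \cite{GGP} by root numbers. Our main theorem is as follows.

\begin{theorem}\label{thm:A}
Let $\pi$ and $\tau$ be irreducible Harish-Chandra modules of $G(V)$ and $G(W)$. Let $\varphi$ be the parameter of $\pi\boxtimes\tau^\vee$ and $\rho$ its character of $S_\varphi$, normalized as in \cite{GGP}. Then for all $j\geq0$,
\[
\dim\Ext^j_{(\h,K_H)}(\pi,\tau)=\dim\Hom_{S_\varphi}\big(\rho\chi_\varphi,\,N_j(\varphi)\big).
\]
\end{theorem}

For instance, if $\varphi$ is generic then $O$ is open and the higher Ext groups vanish. If $\varphi$ is not generic and $L(s,\varphi,M)$ is regular at $\frac12$, then $\cW$ is a local system near $O$ and all the Ext groups vanish. In general the answer is geometric; we do not have a closed combinatorial rule for $N_j(\varphi)$. In degree zero the theorem also applies to the smooth globalizations.

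\begin{theorem}\label{thm:B}
There is a nonzero continuous $H$-map $\pi^\infty\to\tau^\infty$ if and only if $\rho=\chi_\varphi$ and $N_0(\varphi)\neq0$. Moreover, let $\Sigma$ be a small slice to $O$ at $y$.
\begin{enumerate}
\item[(a)] If $N_0(\varphi)\ne0$, then $c(z)<c(y)$ for all $z\in\Sigma\smallsetminus\{y\}$.
\item[(b)] If $\{y\}\times(L_y\cap L_\lambda)$ is an irreducible component of $\{(z,v):z\in\Sigma,\ v\in L_z\cap L_\lambda\}$, then $N_0(\varphi)\neq0$.
\end{enumerate}
\end{theorem}

Here is the idea of the proof. We enlarge both groups by inducing with very large parameters. This changes neither side of Theorem \ref{thm:A}, and it takes every unitary or orthogonal pair to a split orthogonal pair. For a split group, projective Harish-Chandra modules correspond to intersection complexes on $Y$. So $H$-coinvariants and $\Ext^*(\cW,-)$ become two functors on one category, and we show that they are isomorphic (Theorem \ref{thm:iso}). The point is that both factor through translation to the walls of the Weyl chamber, and both change in the same way when $\lambda$ crosses a hyperplane defined by a weight of $M$. These properties determine a functor in codimension one, and the coinvariants turn out to be reflexive.

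General Spin groups are needed even though they do not appear in the statements. We move $\lambda$ by tensoring with spin representations, because these are minuscule and contain $H$-fixed vectors.

Several ingredients are borrowed. That $M$ should control the branching functor is the prediction of Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}; see also \cite{BFT}. The Weil sheaf is Lysenko's theta sheaf \cite{Ly}. Section \ref{s:soergel} follows Soergel's method \cite{So}, and for regular integral $\lambda$ its equivalence is due to Bezrukavnikov and Vilonen \cite{BV}. Localization in codimension one goes back to \cite{AJS}. The hyperplanes above are the ``fences'' of Kobayashi and Speh \cite{KS2, Ko}. Construction (S) of Section \ref{s:red} comes from \cite{GGP, MW}, and restricting a cohomologically induced module to an open orbit is a method of Oshima \cite{Os2}.

The paper is organized as follows. Section \ref{s:weil} treats the Weil sheaf, and Section \ref{s:param} lists the results that we quote on parameters. Section \ref{s:coinv} contains the basic properties of coinvariants. Section \ref{s:red} is the reduction to the split case. Sections \ref{s:soergel} and \ref{s:comp} set up and compare the two functors. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{s:end} and \ref{s:zero}.

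\begin{center}Notation and Terminology\end{center}

Lie algebras are complexified, $K\supseteq K_H$ are maximal compact subgroups, and $\mathfrak Z$ is the center of $U(\g)$. For a $(\g,K)$-module $Z$ we put
\[
H_j(Z)=H_j(\h,K_H;Z),\qquad F(Z)=H_0(Z).
\]
Thus $\Ext^j_{(\h,K_H)}(\pi,\tau)$ is dual to $H_j(\pi\boxtimes\tau^\vee)$. The standard module with Langlands quotient $\Pi$ is $\Delta(\Pi)$. The character of $S_\varphi$ attached to $\Pi$ is called its \emph{label}. A \emph{relevant form} of $(G,H)$ is obtained by replacing $W$ with a pure inner form and keeping $e$.

Sheaves are equivariant. Weights are those of mixed Hodge modules, with a square root of the Tate twist adjoined. The complex $\IC(O,\rho)$ is normalized to be $\rho$ in degree $0$ on $O$.

\section{The Weil sheaf}\label{s:weil}

\subsection{Definition}
Fix a symplectic space of dimension $2r$. Consider the smooth stack of triples $(L,L',\cB)$, where $L,L'$ are Lagrangians and $\cB$ is a line with $\cB^2\simeq\det L\otimes\det L'$. The stratum $\dim L\cap L'=c$ has codimension $c(c+1)/2$. On it the symplectic form identifies $\det L\otimes\det L'$ with $\det(L\cap L')^2$. The two compatible isomorphisms $\cB\simeq\det(L\cap L')$ define a local system $\cL_c$ of order two. We put
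\[
\cW(L,L')=\IC(\cL_0)\oplus\IC(\cL_1)[-1](-\tfrac12).
\]
The complex $\cW$ of the introduction is the pullback $\cW(L_z,L_\lambda)$. It lives on the gerbe of square roots over $Y/Q$, or on $Y/Q$ itself once a square root is given.

\begin{lemma}[cf.\ \cite{Ly}]\label{l:weil}
The restriction of $\cW(L,L')$ to the stratum $c$ is $\cL_c[-c]$, and it is pure of weight zero. Adding a symplectic space with a transverse pair of Lagrangians does not change $\cW(L,L')$.
\end{lemma}
\begin{proof}
Fix $L'$ and a Lagrangian complement. The Lagrangians transverse to the complement are the graphs of the forms $b\in\Sym^2L'^*$, and $L\cap L'$ is the radical of $b$. Take $\cB=\det L'$ on this chart. We claim that
\begin{equation}\label{e:gauss}
\cW(L,L')=\pr_!\C_\Omega[r],\qquad \Omega=\{(b,v)\in\Sym^2L'^*\times L':\operatorname{Re}b(v)\le0\}.
\end{equation}
The stalk of the right side at a form of corank $c$ is a line in degree $c$. The orthogonal group of the nondegenerate part acts on it by the determinant, so these lines form $\cL_c$. On the other hand, the right side is the Fourier--Sato transform of the direct image of $\C$ under the finite map $v\mapsto v^2$. So it is a shifted sum of two simple perverse sheaves. They are separated by the action of $-1\in\GL(L')$, that is, by the parity of $c$. This proves \eqref{e:gauss}.

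The stalks are pure because the slices are cones. The last assertion holds because $b\mapsto b\oplus b_0$, with $b_0$ nondegenerate, is transverse to the strata.
\end{proof}

\subsection{Changing one Lagrangian}
Let $L'$ and $L''$ be Lagrangians whose intersection $I$ has dimension $r-1$. Let $\Gamma$ be their common stabilizer and $u$ its character on $L'/I$. Use square roots related by $\cB''=\cB'\otimes u^{-1}$, and write $\cW'=\cW(L,L')$, $\cW''=\cW(L,L'')$ with $L$ variable. Fix a maximal torus $T\subseteq\Gamma$.

\begin{lemma}\label{l:cross}
There is a $\Gamma$-equivariant morphism $\cW'\to\cW''[1]$ with the following property. At a $T$-fixed $L$, its $T$-equivariant stalk is a nonzero multiple of $u$ if $u$ is a weight of $L$, and a nonzero constant otherwise.
\end{lemma}
\begin{proof}
After adding a plane with a transverse pair of lines, we may ignore the point $L=L''$. The $\Gamma$-orbits are classified by $c'=\dim L\cap L'$ and $c''=\dim L\cap L''$, where $|c'-c''|\le1$. By Lemma \ref{l:weil} and Verdier duality, an orbit of codimension $d$ contributes to $\Ext^k_\Gamma(\cW',\cW'')$ only if $k-(2d-c'-c'')$ is even and nonnegative.

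Let $-1\in\Gamma$ act trivially on $\cB'$. It then acts on the two local systems by $(-1)^{c'}$ and $(-1)^{c''+1}$. Hence only orbits with $c'\ne c''$ contribute, all in odd degrees, and the long exact sequences split. Degree one comes only from the divisors $(c',c'')=(1,0)$ and $(0,1)$. On each of them the two local systems are isomorphic by definition. So $\Ext^1_\Gamma$ has dimension two.

The same count applies on the chart $\Sym^2L'^*$, with the stabilizer of $I$ in $\GL(L')$ in place of $\Gamma$. Here we take the complement of $L'$ to meet $L''$ in a line. So it suffices to give the morphism on this chart. There $\cW''$ is pulled back from $\Sym^2I^*$, and we use restriction to $v\in I$ in \eqref{e:gauss}.

If $c''=c'+1$, this restricts from a hyperbolic plane to an isotropic line, and is bijective on the stalk. If $c'=c''+1$, it restricts from the radical to a hyperplane, and is a nonzero Euler class. Every orbit except $\{L''\}$ meets the chart, so all the stalks in question are nonzero.

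Finally, a fixed point $L$ lies on the projective line obtained by varying its component in the plane of weights $\pm u$. The kernel of $u$ acts trivially on this line. By Lemma \ref{l:weil} there is no nonzero morphism $\cW'\to\cW''[k]$ on it with $k<0$. Hence the stalk is a polynomial in $u$ alone.
\end{proof}

\section{On Langlands parameters}\label{s:param}

We quote three groups of results.

\subsection{Labels}\label{ss:labels}
(See \cite[Ch.~12--13]{ABV} and \cite[\S5.6]{Ka}.) To $\varphi$ are attached a real torus $T_\varphi$, a system of positive imaginary roots, and a surjection $\pi_0(\hat T_\varphi^{\rm Gal})\to S_\varphi$. The members of the Vogan packet arise from embeddings of $T_\varphi$ into pure inner forms. The quotient of two labels is the class in $H^1(\R,T_\varphi)$ that compares the two embeddings.

A simple imaginary root $\alpha$ is noncompact for the member with label $\rho$ if and only if $\rho(m_\alpha)=1$. Here $m_\alpha=\alpha(-1)\in\hat T_\varphi$, an element of the connected centralizer of $y$. If the center of the group is a split torus, then $H^1(\R,T_\varphi)$ is detected by the imaginary roots, so the $m_\alpha$ generate $S_\varphi$.

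\subsection{The Gan--Gross--Prasad theorem}\label{ss:ggp}
(See \cite{Xue, Ch}.) The member $\Pi_\chi$ with label $\chi_\varphi$ lives on a relevant form. If $\varphi$ is generic, it has a nonzero $H$-invariant linear form.

For any $\varphi$ it follows that
\[
F(\Delta(\Pi_\chi))\ne0.
\]
Indeed, a general deformation of the Langlands exponents makes $\varphi$ generic and does not change $\chi_\varphi$. The family generated by the lowest $K$-types has coherent coinvariants by Lemma \ref{l:fin}, and their support is closed. If $\lambda$ is regular, the same argument applies to the deformation along the whole split part of $T_\varphi$.

\subsection{Vogan duality}\label{ss:vogan}
(See \cite{Vo82} and \cite[Ch.~15--17]{ABV}.) There is a perfect pairing between virtual representations of the pure inner forms with parameter in $Y$ and virtual sheaves on $Y/Q$. Up to signs, which are trivial for the split form, the irreducible representations $J$ are dual to their intersection complexes $\IC_J$. The standard modules are dual to the extensions by zero. Translation onto and out of walls is adjoint to pullback and pushforward along the maps $Y/Q\to Y/Q'$.

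In particular, the composition factors of the kernel of $\Delta(J)\to J$ have strictly larger orbits than $J$. Also, only local systems belonging to the same real form as $J$ occur in $\IC_J$. Hence intersection complexes of different real forms have no Ext groups between them, as one sees after pulling back to the case where $Q$ is a Borel subgroup. By \cite{LV}, the stalks of all intersection complexes are even and pure.

\section{Coinvariants}\label{s:coinv}

In the orthogonal case we also use the group
\[
\tilde G=(\GSpin(V)\times\GSpin(W))/\GL_1,
\]
with $\GL_1$ embedded diagonally. It contains $H=\SO(W)$. This section applies equally to $\tilde G$ and to the groups obtained from it by enlarging the center by a split torus.

\subsection{Projective modules}
Let $\bP=U(\g)/U(\g)\mathfrak k$. Its endomorphism ring $\D$ is the polynomial ring of Weyl invariant functions on $\mathfrak a^*$. The modules $\bP\otimes E$, with $E$ algebraic, are projective and generate the category of $(\g,K)$-modules. Let $H_0\subseteq H$ be the group $G(W_0)$ of a definite subspace $W_0$ of dimension $\min(|p-q|,|p+1-q|)$.

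\begin{lemma}\label{l:fin}
The module $F(\bP\otimes E)$ is finitely generated over $\D$ and over $\mathfrak Z$. Over $\D$ it is torsion free of rank $\dim E^{H_0}$. If $V$ is a split quadratic space of even dimension, it is reflexive.
\end{lemma}
\begin{proof}
Let $\mathfrak q\subseteq\mathfrak p^*$ be the annihilator of $\mathfrak p\cap\h$. By the Poincar\'e--Birkhoff--Witt theorem, $\bP\otimes E$ is projective over $(\h,K_H)$ and
\[
\gr F(\bP\otimes E)=(\C[\mathfrak q]\otimes E)^{K_H}.
\]
All the assertions can be checked on this graded module.

Apart from central coordinates, a point of $\mathfrak q$ consists of maps $A:W_+\to W_-$ and $A':W_-\to W_+$, a vector $b\in W_-$ and a covector $b'$. In the orthogonal case $A'=A^t$ and $b'=b^t$. The map $\mathfrak q\to\operatorname{Spec}\gr\D$ records the characteristic polynomials of $AA'$ and $AA'+bb'$. In the orthogonal case it also records the determinant of $A$ or $(A\ b)$ when that matrix is square. We have
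\[
\det(z-AA'-bb')/\det(z-AA')=1-b'(z-AA')^{-1}b.
\]
By the first fundamental theorem of invariant theory, $\C[\mathfrak q]^{K_H}$ is therefore finite over $\gr\D$, and so over $\gr\mathfrak Z$. Diagonalizing $A$ and $A'$, one sees that the map is dominant and that its general fiber is one orbit with stabilizer $H_0(\C)$. This gives torsion freeness and the rank.

In the split case $(p,q)=(n,n+1)$. It suffices to show that no divisor of $\mathfrak q$ has image of codimension two or more, for then coprime elements of $\gr\D$ form a regular sequence on $\C[\mathfrak q]$. For general $A$ the map is finite in $b$, which handles divisors that dominate the space of $A$. Any other irreducible divisor is a condition on $A$ alone.

Outside codimension two, $A$ has full rank and $AA^t$ is cyclic. Indeed, $A\mapsto AA^t$ is smooth from matrices of full rank onto symmetric matrices of corank one, and among the latter the noncyclic ones have codimension two. For cyclic $AA^t$, the map $b\mapsto b^t(z-AA^t)^{-1}b$ amounts to squaring in $\C[AA^t]$, so its image has dimension $n+1$. The invariants of $A$ define an equidimensional map \cite{KR}. So the image of the divisor has codimension at most one.
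\end{proof}

A module of finite length has a resolution by summands of completions of the $\bP\otimes E$ at ideals of $\mathfrak Z$. These are acyclic by flatness. Hence they compute $H_j$, and $H_j$ is finite dimensional.

\subsection{Automatic continuity}
Special cases of the next statement are in \cite{Ja}.

\begin{prop}\label{p:cont}
Every $(\h,K_H)$-invariant form on a module $Z$ of finite length extends continuously to $Z^\infty$.
\end{prop}
\begin{proof}
Let $\nu\in\mathfrak a^*$ have dominant real part, and let $(\mathcal O,\m)$ be the completed local ring at $\nu$. By \cite{K69, KR}, $I=\bP\otimes_\D\mathcal O$ is the spherical principal series over $\mathcal O$. The module $Z$ is a quotient of a finite sum of modules $(I/\m^kI)\otimes E$. Since globalization is exact, it suffices to treat these.

The group $H$ has an open orbit with stabilizer $H_0$ on the minimal flag manifold of $G$. Integrals over it converge in a cone and continue meromorphically; see \cite{Fr}. Clearing denominators, we get $d=\dim E^{H_0}$ holomorphic families of continuous invariant forms, generically independent. By Lemma \ref{l:fin} they embed $F(I\otimes E)$ into $\mathcal O^d$. By the Artin--Rees lemma, every form on $F(I\otimes E)/\m^k$ is a finite combination of their derivatives at $\nu$.
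\end{proof}

\subsection{Translation}
Assume $V$ is quadratic. Let $E$ be an irreducible algebraic representation of $\tilde G$ with an $H$-fixed vector $t$ and an extreme weight $\mu$. Let $Z$ have infinitesimal character $\lambda$, and assume that $\lambda+\mu$ is not conjugate to $\lambda+\mu'$ for any other weight $\mu'$ of $E$. Let $Z_\mu$ be the corresponding summand of $Z\otimes E$. We have $H$-maps
\[
f:Z\to Z_\mu,\quad v\mapsto\pr_\mu(v\otimes t),\qquad b:Z_\mu\to Z,
\]
where $b$ is contraction with the $H$-fixed covector taking the value $1$ on $t$.

Suppose $\dim V=2n+2$. By a \emph{spin module} we mean the product of a half-spin representation for $V$ with the dual of the spin representation for $W$. It is minuscule and has an $H$-fixed vector. The weights of $M$ are the linear forms $u=\pm\lambda_a\pm\nu_b$ in the usual coordinates of the two factors. From now on, $\alpha$ denotes a root of the dual group unless it is called imaginary.

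\begin{lemma}\label{l:scalar}
The map $bf$ acts on every $H_j(Z)$ by a scalar $c_\mu(\lambda)$. Here $c_\mu$ is a rational function that depends neither on $Z$ nor on the real form.
\begin{enumerate}
\item[(a)] If $E=V_\C\boxtimes\C$ and $\mu=\pm(1,0,\dots,0)$, then $c_\mu$ is a quotient of products of linear factors, each of which involves $\lambda_1$.
\item[(b)] If $E$ is a spin module, then up to a nonzero constant
\[
c_\mu(\lambda)=\prod_{u(\mu)=-1}\big(u(\lambda)-\tfrac12\big)\Big/\prod_{\alpha(\mu)=1}\alpha(\lambda).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Kostant's characteristic identity (see \cite{BG}), $\pr_\mu$ is a polynomial in any element of $\mathfrak Z$ that separates $\lambda+\mu$ from the $\lambda+\mu'$. Its denominators are the differences of the eigenvalues. So $bf$ is given by an element of $U(\g)^H$ that depends rationally on $\lambda$. By \cite{Kn}, such an element acts on the functor $F$ as an element of $\mathfrak Z$. It then does so on the derived functors too. Part (a) is the Gelfand--Tsetlin formula; see \cite[Theorems 3.2 and 3.3]{Ko}.

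We prove (b). As $E$ is minuscule, $\lambda+\mu$ fails to be separated in codimension one only on the hyperplanes $\alpha=0$ with $\alpha(\mu)=1$. The Casimir element shows that the poles there are at most simple.

Let $\varrho$ be the half sum of the positive roots of $G$. The representation $E_\kappa$ of highest weight $\kappa$ has an $H$-fixed vector $v$ exactly when $\kappa$ interlaces. This means $u_k(\kappa)\geq0$ for $2n+1$ \emph{simple} weights $u_k$ of $M$, which satisfy $u_k(\varrho)=\frac12$. For such $\kappa$,
\[
c_\mu(\kappa+\varrho)=\|\pr_\mu(v\otimes t)\|^2/\|v\otimes t\|^2 .
\]
This is bounded, so $\deg c_\mu\le0$. It is nonzero if $\mu$ is dominant, and it vanishes if $u_k(\kappa)=0$ and $u_k(\mu)=-1$.

Now $c_{w\mu}(w\lambda)=c_\mu(\lambda)$, and every weight of $M$ is conjugate to a simple one. Hence $c_\mu\ne0$, and it vanishes on each hyperplane of the stated numerator. The numerator and the denominator both have $n(n+1)$ factors, so (b) follows.
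\end{proof}

Suppose that $(Z_\mu)_{-\mu}\simeq Z$ and $c_\mu(\lambda)c_{-\mu}(\lambda+\mu)\neq0$. Then there are injections in both directions between the finite dimensional spaces $H_j(Z)$ and $H_j(Z_\mu)$. So $f$ is an isomorphism on all $H_j$.

\section{Reduction to the split case}\label{s:red}

\subsection{Three constructions}
Each construction below gives an orthogonal pair $W^+\subset V^+$, with groups $(G^+,H^+)$. It also gives an exact functor $Z\mapsto Z^+$ on modules with a fixed infinitesimal character. Cohomological induction is the functor $\mathcal L_S$ of \cite{KV}, and $m$ is a large integer.

\smallskip
(U) Let $V$ be Hermitian. Let $V^+$ be the underlying real quadratic space and $W^+=W\oplus\R e$. Then $G$ is the Levi factor of the $\theta$-stable parabolic subgroup of $G^+$ that fixes $(V^{1,0},W^{0,1})$. We induce $Z\otimes(\det^m\boxtimes\det^{-m})$ cohomologically, with the sign of $m$ that gives the good range.

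\smallskip
(D) Let $V$ be quadratic, $W^+=V$ and $V^+=V\oplus\R e'$ with $e'$ positive. Then $\SO(2)\times G$ is the Levi factor of the $\theta$-stable parabolic subgroup of $G^+$ that fixes $\C(e'+ie)$. Let $\kappa$ be the quadratic character of $\SO(W)$ given on the maximal compact subgroup by the determinant on $W_+$. We induce $e^{im\vartheta}\boxtimes(Z\otimes\kappa)$ cohomologically, again in the good range.

\smallskip
(S) Take $V^+$ as in (D), but with $e'$ negative. Put $Z^+=\Ind(|\cdot|^s\boxtimes Z)$, where $s$ is generic and $\operatorname{Re}s$ is large. Afterwards we change the sign of the quadratic form, so that $e'$ becomes positive.

\smallskip
These functors take irreducible modules to irreducible modules, and $\Delta(\Pi)^+=\Delta(\Pi^+)$; see \cite[Ch.~VIII and XI]{KV}. The parameter $\varphi^+$ is as follows (cf.\ \cite{MR}). In case (U) it is $(\Ind\varphi_V\eta,\ \Ind\varphi_W\eta^{-1})$, where $\eta$ is a large power of $z/|z|$. In case (S) one adds $|\cdot|^{s}\oplus|\cdot|^{-s}$ to $\varphi_W$. In case (D) one adds to $\varphi_W$ a two-dimensional discrete parameter $D$ of large weight. No twist appears here: cohomological induction multiplies each inducing character of $\GL_1(\R)$ by the sign character, and $\kappa$ restores it.

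In each case there is a natural surjection $S_{\varphi^+}\to S_\varphi$. In case (D) its kernel is generated by $-1$ on $D$.

\begin{prop}\label{p:red}
In each of the three cases the following hold.
\begin{enumerate}
\item[(a)] $H_j(Z^+)\simeq H_j(Z)$ for all $j$.
\item[(b)] $N_j(\varphi^+)$ is the pullback of $N_j(\varphi)$.
\item[(c)] If $\Pi_1,\Pi_2$ live on relevant forms and have parameter $\varphi$, then the quotient of the labels of $\Pi_1^+,\Pi_2^+$ is the pullback of that for $\Pi_1,\Pi_2$.
\item[(d)] In case (D), suppose that $V^+$ is split of even dimension. Then the conjugate of $Z^+$ by a similitude with negative multiplier has no homology.
\end{enumerate}
\end{prop}
\begin{proof}
Consider (a) in cases (U) and (D). We use \cite[Theorem 4.1]{Os1}, which says the following. Let $\iota:C\to X$ be the $K$-orbit of the base point in a homogeneous space $X=G/G'$, and let $K'$ be a Levi factor of $K\cap G'$. Twist $\iota_+\mathcal O_C$ by $\det(\mathfrak k/\mathfrak k')$ and by the bundle associated with a $(\g',K\cap G')$-module $Z$. Then its $k$-th cohomology is the $(d-k)$-th derived Bernstein induction of $Z\otimes\det(\g/\g')$, where $d=\dim (K\cap G')/K'$.

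So $Z^+=\Gamma(X,\mathcal N)$, where $X$ is the partial flag variety and $\mathcal N$ is supported on a closed orbit $C$. The base point has an open $H^+(\C)$-orbit $X_0$ with stabilizer $H(\C)$. Its complement is the divisor of an invariant section $t$ of an ample line bundle $\mathcal O(1)$. In case (D), $t=\langle\,\cdot\,,e'\rangle$. In case (U), $X_0$ consists of the transverse pairs of isotropic subspaces and $t$ is the pairing of pure spinors. By Witt's theorem, $C\cap X_0$ is a single orbit of $K_{H^+}(\C)$.

Put $Z_k=\Gamma(X,\mathcal N(k))$, a module for $\tilde G^+$. In the good range, multiplication by $t$ is the map $f:Z_k\to Z_{k+1}$ of Lemma \ref{l:scalar}. For large $m$ all the linear factors in that lemma are nonzero for every $k\geq0$. Hence
\[
H_j(Z^+)=\varinjlim H_j(Z_k)=H_j(\Gamma(X_0,\mathcal N)).
\]
Now apply the quoted theorem to $X_0=H^+/H$, where $d=0$. The character $\det(\mathfrak k_{H^+}/\mathfrak k_H)$ is trivial in case (U) and equals $\kappa$ in case (D). So $\Gamma(X_0,\mathcal N)$ is the Bernstein induction of $Z|_H$ to $H^+$, and the higher derived inductions vanish. Shapiro's lemma gives (a).

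In (d) the orbit $C$ consists of isotropic lines in the negative part of $V^+$. Then $t$ vanishes on $C$, so the same limit is zero.

In case (S) we use Proposition \ref{p:cont}. A continuous form on $Z^+$ that is supported on the boundary $t=0$ of the open orbit $H^+/H$ is killed by a power of $t$. If it is invariant, it is zero by Lemma \ref{l:scalar}(a). Conversely, an $H$-invariant form on $Z$ gives an invariant form on $Z^+$ by a convergent integral over $H^+/H$. With Frobenius reciprocity we get a natural isomorphism $F(Z^+)\simeq F(Z)$, for all $Z$ of finite length with the given generalized infinitesimal character.

By Lemma \ref{l:fin} this isomorphism passes to the completions $\hat P$ of the modules $\bP\otimes E$. The modules $\hat P^+$ are acyclic, because the factor of $\bP$ belonging to $\SO(V)=H^+$ is projective. Resolving $Z$ gives (a).

For (b) in cases (U) and (D), let $\ell$ be the span of the large positive weights of $\lambda^+$ in each enlarged standard representation. Consider the open set of $z\in Y^+$ for which $\ell$ and $z\ell$ are in duality. The unipotent radical of the stabilizer of $\ell$ in $\hat G^+_{\gamma^+}$ acts simply transitively on the possible spaces $z\ell$. Fixing $z\ell$ identifies this open substack with $Y/Q$ in case (U) and with a $\mu_2$-gerbe over $Y/Q$ in case (D).

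On this open set, $M^+$ is the sum of $M$ and a space in which $z$ exchanges the large positive and the large negative weights. In that space the two Lagrangians are transverse. By Lemma \ref{l:weil}, $\cW^+$ is the pullback of $\cW$. In case (S), $Y$ and the Lagrangians are unchanged and $Q$ gains a torus that acts trivially. Since $N_j$ commutes with smooth pullback, (b) follows.

Finally, the embedding of $T_{\varphi^+}$ extends that of $T_\varphi$ by a factor that does not depend on the member of the packet. So (c) follows from \S\ref{ss:labels}.
\end{proof}

\subsection{Reaching a split pair}\label{ss:reach}
Put $\delta=q-p$ for an orthogonal pair. Construction (D) replaces $\delta$ by $\delta-1$, and (S) replaces it by $1-\delta$. Apply (U) if needed, then (D) until $\delta\le-2$, then (S), and then (D) until $\delta=1$. We arrive at a split space of dimension $2n+2$ with $n\geq2$, and the last step is of type (D).

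\section{Projective modules for the split GSpin pair}\label{s:soergel}

\subsection{Setting}
In this section and the next, $V$ is split of dimension $2n+2$ with $n\ge2$. The center of $\tilde G$ is $\GL_1\times\mu_2$. Put
\[
\bG=(\tilde G\times\GL_1)/\mu_2.
\]
This split group contains $H$, has connected center, and is an extension of $\GSO(V)\times\SO(W)$ by $\GL_1$. In its dual group, centralizers of semisimple elements are connected. We extend the spin modules to $\bG$, and we call \emph{elementary} the characters of $\bG$, the spin modules, and their twists and duals. Their weights generate the character lattice $X^*$ of a split maximal torus $T$.

Fix a parameter of $\GSO(V)\times\SO(W)$, viewed as one of $\bG$, with data $\lambda_0,\gamma,Y$. Let $\sW$ be the Weyl group of $\hat\bG_\gamma$ and $B\supseteq\hat T$ a Borel subgroup of $\hat\bG_\gamma$. Let $\Lambda^+$ be the set of $B$-dominant elements of $\lambda_0+X^*$. Each $\lambda\in\Lambda^+$ has a stabilizer $\sW_\lambda$ and a parabolic subgroup $Q_\lambda\supseteq B$. The set $\Xi=Y\cap\hat T$ is one $\sW$-orbit.

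Let $R$ be the ring of formal power series on $\operatorname{Lie}\hat T$, and let $R_\lambda=R^{\sW_\lambda}$. We complete all equivariant cohomology groups. Then
\[
A:=H_B^*(Y)\simeq R^{\sW_x}\otimes_{R^\sW}R\subseteq\prod_{\Xi}R,\qquad H^*_{Q_\lambda}(Y)=A^{\sW_\lambda}=:A_\lambda,
\]
where $x\in\Xi$. Since $\sW_x$ is a reflection group, $A^\sW\simeq R^{\sW_x}$ is regular.

Write $I(\lambda,\epsilon)$ for the principal series with exponent $\lambda$ and sign character $\epsilon\in X^*/2X^*$. Its point of $\hat T$ is $\exp\pi i(\lambda+\epsilon)$.

For $\lambda\in\Lambda^+$ with $x=\exp(\pi i\lambda)\in\Xi$, put $P_\lambda=\bP\otimes_\D R_\lambda$. Let $\cE_\lambda$ be the constant sheaf on the closed orbit $Q_\lambda x$. Apply translation functors to the $P_\lambda$, and take sums and summands. This gives categories $\cP_\lambda$ for all $\lambda\in\Lambda^+$. Likewise, applying pullbacks and pushforwards to the $\cE_\lambda$ gives categories $\mathcal G_\lambda$ of semisimple complexes on $Y/Q_\lambda$, with morphisms $\Ext^*$.

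We call $\lambda\to\lambda'=\lambda+\mu$ a \emph{step} if both lie in $\Lambda^+$ and $\mu$ is a weight of an elementary module $E$. Because $E$ is minuscule, every $\lambda+\mu$ is $\sW_\lambda$-conjugate to a dominant element. So $\Lambda^+$ is connected by steps, and $-\otimes E$ is a sum of translation functors $T_\lambda^{\lambda'}$. By \cite{BG},
\begin{equation}\label{e:step}
T_\lambda^{\lambda'}\simeq T_\nu^{\lambda'}T_\lambda^\nu,\qquad\text{where }\sW_\nu=\sW_\lambda\cap\sW_{\lambda'}.
\end{equation}
Every $K$-type occurs in a tensor product of elementary modules. So $\cP_\lambda$ contains a projective cover $P_J$ of each irreducible $J$ with parameter in $Y/Q_\lambda$.

\subsection{The equivalence}
\begin{prop}\label{p:soergel}
There are equivalences $\cP_\lambda\simeq\mathcal G_\lambda$ that take translation onto and out of walls to pushforward and pullback. Both categories are the same full subcategory of $A_\lambda$-modules, on which these functors are restriction and induction.
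\end{prop}
\begin{proof}
Let $\VV(Z)$ be the dual of the space of continuous Whittaker functionals, extended to $\cP_\lambda$ by limits. It is exact and has rank one on principal series \cite{K78}. It turns translation onto and out of walls into restriction and induction between the rings $R_\lambda$ \cite{K78, Ba}. Let $A^\sW$ act on $P_\lambda$ through $R^{\sW_x}\subseteq R_\lambda$, and on its translates by functoriality.

Extend scalars from $R^\sW$ to the fraction field of $R$. Then $P_\lambda\otimes E$ becomes a direct sum of generic principal series $I(\lambda+\mu+\xi,\mu)$, all attached to the same $x$. These are irreducible, and two of them are isomorphic only when they are conjugate. So their isomorphism classes are separated exactly by the characters of the rings $A_{\lambda'}$. It follows that all morphisms commute with $A^\sW$, and that $\VV$, as a functor to $A_{\lambda'}$-modules, is generically fully faithful.

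The module $P_\lambda/\m P_\lambda$ is a standard principal series. So each of its nonzero submodules has a Whittaker functional \cite[Theorem 6.2]{Vo78}. By adjunction the same holds after tensoring with $E$. Therefore
\[
\Hom(P,P_\lambda\otimes E)\longrightarrow\Hom_{\mathfrak Z}(\VV P,\VV(P_\lambda\otimes E))
\]
is a map of free $R_\lambda$-modules that is injective modulo $\m$. Its cokernel is torsion free, so $\VV$ is fully faithful.

On $\mathcal G_\lambda$ we use the equivariant cohomology $\HH$. It turns pushforward and pullback into restriction and induction, compatibly with both adjunctions. So it suffices to check full faithfulness with target $\cE_\lambda$. By \S\ref{ss:vogan}, $\HH(\cE|_{Q_\lambda x})$ is free over $R_\lambda$, and $\Ext^*(\cE,\cE_\lambda)$ is its dual. By the localization theorem it is then enough to show that $\HH(\cE)\to\HH(\cE|_{Q_\lambda x})$ is surjective.

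View $Y/Q_\lambda$ as the quotient of the flag variety $\hat\bG_\gamma/Q_\lambda$ by the centralizer of $x$. We may assume that $\cE$ is the direct image of the constant sheaf on a smooth projective variety with finitely many $\hat T$-fixed points. For a cocharacter that attracts a neighborhood to the base point, the fiber over that point is a closed union of Bia\l ynicki-Birula cells. So restriction to the fiber is surjective in $\hat T$-equivariant cohomology. The required surjectivity follows by faithful flatness of $R$ over $R_\lambda$.

Finally $\VV P_\lambda\simeq R_\lambda\simeq\HH\cE_\lambda$, so the two images coincide.
\end{proof}

\begin{prop}\label{p:match}
The equivalence takes $P_J$ to $\IC_J$.
\end{prop}
\begin{proof}
By translation out of walls we may assume that $\lambda$ is regular. By \S\ref{ss:vogan}, the multiplicity of $P_J$ in an iterated translate of some $P_{\lambda_1}$ equals that of $\IC_J$ in the corresponding complex. The same holds for the wall-crossings of any $P_{J'}$ and $\IC_{J'}$. So $P_J$ goes to $\IC_{\psi(J)}$, where the permutation $\psi$ preserves the matrices of the wall-crossing functors.

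Suppose that the orbit of $J$ is not closed. Then some simple integral root is noncompact imaginary or a complex ascent for $J$. Otherwise the imaginary roots would be spanned by compact simple ones, which in a split group forces the Cartan subgroup to be split. Thus $\IC_J$ is a summand, with full support, of a wall-crossing of some $\IC_{J'}$ of dimension one less. By induction, $\IC_J$ is a summand, with full support, of an iterated translate of some $\cE_{\lambda_1}$. This translate also contains $\IC_{\psi(J)}$. So $\psi$ does not enlarge supports, and being a permutation it preserves them.

It follows that $\psi$ commutes with the cross action of complex simple roots. These actions can make any simple imaginary root simple, and then its compactness is read off from the wall-crossing functor. So $J$ and $\psi(J)$ have the same label by \S\ref{ss:labels}.
\end{proof}

From now on we identify $\cP_\lambda$ with $\mathcal G_\lambda$.

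\begin{lemma}\label{l:parity}
Let $\cE$ be an intersection complex on $Y/Q_\lambda$, and let $\mathcal F$ be a sum of complexes each having stalks in degrees of one parity. Then $\Ext^*(\mathcal F,\cE)$ surjects onto the same group over any open union of orbits. A morphism that vanishes outside a closed union $Y'$ of orbits is a sum of composites through intersection complexes supported on $Y'$.
\end{lemma}
\begin{proof}
The stabilizers have even cohomology, so the long exact sequences split. For the second assertion let $O'$ be open in $Y'$. Near $O'$ the morphism factors through the costalk of $\cE$, which is a sum of shifted local systems. Extend both factors by the first assertion, subtract, and use induction.
\end{proof}

\section{Comparison of the two functors}\label{s:comp}

Write $\cP$ for the category attached to $Y/B$, and $T^\lambda:\cP\to\cP_\lambda$ for translation. For $x\in\Xi$ let $I_x\in\cP$ be the constant sheaf on $Bx$. As a representation, $T^\lambda I_x$ is the principal series $I(\lambda+\xi,\epsilon)$ over $R$, where $\exp\pi i(\lambda+\epsilon)=x$. For a step $\lambda\to\lambda'$ put
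\[
d_x(\lambda,\lambda')=\prod u\in R,
\]
the product being over the weights $u$ of $L_{\lambda'}$ that do not occur in $L_\lambda$ and satisfy $u(x)=i$. Note that no weight of $M$ is proportional to a root.

\subsection{A uniqueness statement}
\begin{defn}
A \emph{system} is a family of additive $R_\lambda$-linear functors $F_\lambda$ from $\cP_\lambda$ to finitely generated reflexive $R_\lambda$-modules, for $\lambda\in\Lambda^+$, with two properties.
\begin{enumerate}
\item[(1)] $F_\lambda T^\lambda I_x\simeq R$ for all $x\in\Xi$.
\item[(2)] For each step there is a natural transformation $f_{\lambda\lambda'}:F_\lambda T^\lambda\to F_{\lambda'}T^{\lambda'}$ whose value on each $I_x$ is a unit times $d_x(\lambda,\lambda')$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{l:free}
Let $N$ be a finitely generated $A$-module, reflexive over $R$, of rank one on each component of $\operatorname{Spec}A$. Suppose that for every simple reflection $s$ it is induced from an $A^s$-module. Then $N\simeq A$.
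\end{lemma}
\begin{proof}
Let $\m\subset R$ be the maximal ideal. Consider the group of automorphisms of $N$ that are semilinear for some element of $\sW$ and act trivially on $N/\m N$. By hypothesis it surjects onto $\sW$. Its kernel is $1+\mathfrak j$, where $\mathfrak j$ is an ideal in the radical of the complete commutative ring $\operatorname{End}_AN$. This kernel is uniquely divisible, so the extension splits.

Thus $\sW$ acts on $N$, and trivially on $N/\m N$. By averaging and Nakayama's lemma, $N^\sW$ generates $N$. But $N^\sW$ is reflexive of rank one over the regular local ring $A^\sW$, hence free.
\end{proof}

\begin{prop}\label{p:unique}
For two systems $(F_\lambda)$ and $(F'_\lambda)$ there are isomorphisms $F'_\lambda\simeq F_\lambda$. Under them the transformations $f_{\lambda\lambda'}$ agree up to units of $A$.
\end{prop}
\begin{proof}
Let $N_\lambda$ be the $A$-module of natural transformations $F'_\lambda T^\lambda\to F_\lambda T^\lambda$. It is reflexive, and of rank one on each component.

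At a prime of height one that is not a root, $A$ is a product of discrete valuation rings. So a functor is determined there by its values on the $I_x$. At a root, $f_{\lambda'\lambda}f_{\lambda\lambda'}$ has unit eigenvalues, so each $f_{\lambda\lambda'}$ is invertible. Hence conjugation by the transformations identifies $N_\lambda$ with $N_{\lambda'}$ in codimension one, and so everywhere. Call this module $N$.

Let $s$ be a simple reflection, with root $\alpha$. Some spin weight has $\alpha(\mu)=1$, so there is $\lambda\in\Lambda^+$ with $\sW_\lambda=\{1,s\}$. Translating out of this wall and back is $R\otimes_{R^s}-$. By adjunction, $N$ is therefore induced from the $A^s$-module of transformations $F'_\lambda\to F_\lambda$. Lemma \ref{l:free} gives $N\simeq A$. The same applies to transformations in the other direction, and to endomorphisms.

Compose generators for the two directions to get an element $a\in A$. It is a unit at the primes of height one that are not roots. By descent to the wall, the ideal $aA$ is stable under each $s$.

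For $\sW_\lambda=\{1,s\}$, the ring $A_\lambda$ is \'etale over $A^\sW$ above the prime $\alpha^2$, hence regular there. So every object of $\cP_\lambda$ is locally projective at that prime, and $F_\lambda$ and $F'_\lambda$ are locally isomorphic. Thus $a$ is a unit at the simple roots, and by $\sW$-stability at all roots. Hence $a\in A^\times$, and generators of $N$ are isomorphisms.

For arbitrary $\lambda$, the module of transformations $F'_\lambda\to F_\lambda$ induces up to $N\simeq A$. So it is free of rank one over $A_\lambda$, and a generator is an isomorphism. The last assertion holds because two generators of $N$ differ by a unit.
\end{proof}

\subsection{The geometric system}
We first choose square roots. The $(-1)$-eigenspace of $\gamma$ in $M$ is a sum of products $M_1\otimes M_2$ of eigenspaces in the symplectic and orthogonal standard representations. Choose one summand from each dual pair. In a self-dual summand choose $M_1\otimes M_2^+$, with $M_2^+$ maximal isotropic and $\hat T$-stable; here $\dim M_1$ is even.

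The determinant of this Lagrangian is congruent modulo squares to a character $\sigma$ of $\hat\bG_\gamma$. The same then holds for every $\hat T$-stable Lagrangian. The centralizer of $x$ and $Q_\lambda$ are connected, so their characters $\sigma^{-1}\det L_x$ and $\sigma\det L_\lambda$ have unique square roots. These define $\cW_\lambda=\cW(L_z,L_\lambda)$ on $Y/Q_\lambda$.

\begin{lemma}\label{l:geo}
The reflexive hulls of the functors $\Ext^*(\cW_\lambda,-)$ form a system.
\end{lemma}
\begin{proof}
By adjunction, composing with $T^\lambda$ amounts to pulling $\cW_\lambda$ back to $Y/B$. So (1) follows from Lemma \ref{l:weil}. A general segment in the dominant chamber joins $L_{\lambda'}$ to $L_\lambda$ through $B$-stable Lagrangians, changing one weight at a time. Composing the morphisms of Lemma \ref{l:cross} gives (2).
\end{proof}

\subsection{The system of coinvariants}
\begin{lemma}\label{l:real}
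The functors $F_\lambda=F|_{\cP_\lambda}$ form a system.
\end{lemma}
\begin{proof}
Reflexivity follows from Lemma \ref{l:fin}, since it can be tested over $R^\sW$. Each generic principal series has an invariant form, and $F(\bP\otimes E)$ has rank $\dim E$. So each has exactly one, which is (1).

Let $\lambda\to\lambda+\mu=\lambda'$ be a step, with $\nu$ as in \eqref{e:step}. For $P\in\cP_\nu$, the object $T_\lambda^{\lambda'}T_\nu^\lambda P$ is the module $R_\nu\otimes_{R_\lambda}P$. Multiplication and comultiplication for the Frobenius extension $R_\lambda\subseteq R_\nu$ give natural maps between it and $T_\nu^{\lambda'}P$. Composing them with $v\mapsto v\otimes t$ and with contraction, we get
\[
f:F(T_\nu^\lambda P)\to F(T_\nu^{\lambda'}P),\qquad b:F(T_\nu^{\lambda'}P)\to F(T_\nu^\lambda P).
\]
We take $f_{\lambda\lambda'}=f$ on objects translated from $\cP$.

On $I_x$, multiplication followed by comultiplication is $\pr_\mu$ times the different of $R_\nu/R_\lambda$. The different is the product of the $\alpha$ with $\alpha(\lambda)=0$ and $\alpha(\mu)=1$. It cancels the poles in Lemma \ref{l:scalar}(b). So up to a unit
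\[
b_xf_x=d_x(\lambda',\lambda)\,d_x(\lambda,\lambda').
\]
At the primes $u$, the map $f$ is a unit times the map $b$ of the reverse step. It therefore suffices to show that $u$ divides $b_x$ whenever $u(\lambda)=\frac12$, $u(\mu)=-1$ and $u(x)=i$.

This is an assertion about the family $I(\,\cdot\,,\epsilon)$ at the generic point of the hyperplane $u=\frac12$. The condition $u(x)=i$ says that $u(\epsilon)$ is even. The family is irreducible at that point, so after conjugating we may assume that $u$ is simple. The subfamily generated by the lowest $K$-types has coherent coinvariants. By (1) they are invertible at the dominant points.

The points $\kappa+\varrho$ with $\kappa\equiv\epsilon\pmod2$, $u(\kappa)=0$ and the other $u_k(\kappa)$ large are Zariski dense in the hyperplane. At such a point the invariant form factors through the Langlands quotient $E_\kappa$. Its composite with $b$ then factors through $E_{\kappa+\mu}$. This has no invariant form, because $u(\kappa+\mu)=-1$. So $b$ vanishes on the hyperplane.
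\end{proof}

\begin{prop}\label{p:surj}
There is a surjective natural transformation $\eta:\Ext^*(\cW_\lambda,-)\to F_\lambda$ whose kernel is the torsion submodule.
\end{prop}
\begin{proof}
The preceding three results give $\eta$ with the stated kernel. Let $F^\circ$ be its image. By Proposition \ref{p:unique}, $F^\circ$ is stable under the maps $f$ on objects translated from $\cP$. Every object of $\cP_\nu$ is a summand of such an object, so $F^\circ$ is stable under $f$ on all of $\cP_\nu$.

For $P\in\cP_\lambda$, the map $F(P)\to F(T_\lambda^{\lambda'}P)$ given by $v\mapsto v\otimes t$ is the unit $P\to T_\nu^\lambda T_\lambda^\nu P$ followed by $f$. So it preserves $F^\circ$. Also $F^\circ(P_\lambda)=F(P_\lambda)$, because $\Ext^*(\cW_\lambda,\cE_\lambda)$ is free. Hence $F^\circ(P_\lambda\otimes E)$ contains $1\otimes t$ whenever $E$ is a tensor product of elementary modules and $t$ is the product of their fixed vectors.

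Suppose $F^\circ\ne F$. By Nakayama's lemma, some irreducible $J$ has a nonzero invariant form $\ell$ that kills the image of $F^\circ(P)$ under every map $P\to J$. Choose $v$ with $\ell(v)\neq0$.

The common stabilizer of the vectors $t$ is $H$. So the functions $k\mapsto\langle ke^*,t\rangle$, with $e^*\in E^*$, span a dense subalgebra of $C(K_H\backslash K)$ by the Stone--Weierstrass theorem. Thus for some $E$ and $e^*$, the $K$-map
\[
\jmath:E\to J,\qquad \jmath(w)=\int_K\langle ke^*,w\rangle\,kv\,dk,
\]
has $\ell(\jmath(t))\ne0$. It extends to $\bP\otimes E\to J$, and so to a finite sum of modules $P_\lambda\otimes E$. It sends $1\otimes t$ to $\jmath(t)$, a contradiction.
\end{proof}

\section{End of proof}\label{s:end}

\subsection{The distinguished label}
Let $O\subseteq Y$ be a $Q_\lambda$-orbit, and write $\cW_\lambda|_O=\cL_O[-c]$. By Lemma \ref{l:parity}, the identity on $O$ extends to a morphism
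\[
v_O:\cW_\lambda\longrightarrow\IC(O,\cL_O)[-c].
\]
The same lemma shows the following.
\begin{itemize}
\item[$(*)$] Every element of $\Ext^*(\cW_\lambda,\IC(O,\rho))$ is a composite through $v_O$ plus a sum of composites through complexes supported on $\overline O\smallsetminus O$.
\end{itemize}

\begin{lemma}\label{l:label}
Let $\Pi$ be an irreducible representation of a relevant form of the split pair $\SO(V)\times\SO(W)$, with $F(\Delta(\Pi))\ne0$. Let $O$ be the orbit for $\bG$ of a lift of its parameter to $\GSO(V)\times\SO(W)$. Then the label of $\Pi$ pulls back to $\cL_O$.
\end{lemma}
\begin{proof}
First let $J$ be a representation of $\bG$ with orbit $O$ and label different from $\cL_O$. By \S\ref{ss:vogan}, no other irreducible module with orbit in $\overline O$ occurs in $\Delta(J)$. So $(*)$ and Proposition \ref{p:surj} show that the surjection $F(P_J)\to F(\Delta(J))$ is zero. This proves the lemma when $\Pi$ lives on the split form.

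In general, enlarge $\Pi$ to a representation $\Pi^+$ of a split pair as in \S\ref{ss:reach}. By Proposition \ref{p:red}(a) the first case applies, so the label of $\Pi^+$ pulls back to $\cL_{O^+}$.

Let $\alpha$ be a simple imaginary root for $\Pi$. It is one for $\Pi^+$ too, with the same compactness. So the two labels agree on $m_\alpha$. Pull the two Weil sheaves back to the stack $Y/Q$ formed with the simply connected cover of $\hat G$. This stack is simply connected, so the choice of square root does not matter, and they agree by the proof of Proposition \ref{p:red}(b). Hence $\cL_O(m_\alpha)=\cL_{O^+}(m_\alpha)$. The $m_\alpha$ generate the component group for $\bG$, so the lemma follows.
\end{proof}

\subsection{The branching functor}
\begin{theorem}\label{thm:iso}
For every $\lambda\in\Lambda^+$, the equivalence $\cP_\lambda\simeq\mathcal G_\lambda$ identifies the functor of $H$-coinvariants with $\Ext^*(\cW_\lambda,-)$.
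\end{theorem}
\begin{proof}
We must show that $\Ext^*(\cW_\lambda,-)$ has no torsion. It suffices to do so after composing with $T^\lambda$, and then the functor depends only on $L_\lambda$. So we may assume that $\lambda$ is regular and congruent to $\lambda_0$ modulo the root lattice of $\bG$. The irreducible modules then come from $\GSO(V)\times\SO(W)$.

Let $v\neq0$ lie in the kernel of $\eta$ on $\cE$, and let $O$ be an orbit that is open in the support of $v$. Let $T_O$ be a maximal torus in the stabilizer of $y\in O$. It has no nonzero fixed vector in the normal space, on which $\lambda+\operatorname{Ad}(y)\lambda$ has negative weights. By the localization theorem and freeness, the equivariant costalk of $\cE$ along $O$ injects into its stalk. Hence $v|_O\neq0$.

By Lemma \ref{l:parity}, we can compose $v$ with a morphism $\cE\to\IC(O,\cL_O)$ and keep $v|_O\ne0$. By \S\ref{ss:vogan} the target belongs to the split form. So we may assume that $\cE=\IC(O,\cL_O)=\IC_J$. By $(*)$, $v$ equals $rv_O$ modulo composites through the boundary, for some $r\in R$ whose restriction to $\operatorname{Lie}T_O$ is nonzero.

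Let $\tilde\Delta$ be the formal deformation of $\Delta(J)$ along $\operatorname{Lie}T_O$, which is the space of its continuous parameters. It is a quotient of $P_J$, and it receives no maps from the projectives attached to the boundary. So $F(\tilde\Delta)$ is generated by the image of $v_O$, and it is killed by $r$.

On the other hand, Lemma \ref{l:label} shows that $\Pi_\chi$ occurs in the restriction of $J$. By \S\ref{ss:ggp}, $F(\tilde\Delta)$ is supported on all of $\operatorname{Lie}T_O$. This is a contradiction.
\end{proof}

\subsection{Weights}
\begin{prop}\label{p:res}
Put $\cC_j=\bigoplus_k\gr^W_{k-j}\pH^k(\cW_\lambda)[j-k]$. On semisimple complexes, the functor $\Ext^*(\cW_\lambda,-)$ has a minimal resolution
\[
\cdots\to\Ext^*(\cC_1,-)\to\Ext^*(\cC_0,-)\to\Ext^*(\cW_\lambda,-)\to0.
\]
Consequently $\dim H_j(J)$ is the multiplicity of $\IC_J$, with all shifts, in $\cC_j$.
\end{prop}
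\begin{proof}
This is a form of the weight complex \cite{Bo}. Let $\mathcal F$ have weights $\le0$. By \cite[\S4.5]{Sa}, the group $\Ext^a$ of mixed Hodge modules from weights $\le w$ to weights $\geq w'$ vanishes if $w<w'+a$. So the surjections $\pH^k\mathcal F\to\gr_k^W\pH^k\mathcal F$ extend to a morphism
\[
\mathcal F\longrightarrow\bigoplus_k\gr^W_k\pH^k\mathcal F[-k].
\]
Its cone again has weights $\le0$. Starting from $\mathcal F_0=\cW_\lambda$, we obtain triangles $\mathcal F_j\to\cC_j\to\mathcal F_{j+1}\to$.

Let $\cE$ be an intersection complex. By pointwise purity, $\Ext^a(\cC_j,\cE)$ and $\Ext^a(\mathcal F_0,\cE)$ are pure of weight $a$. Suppose that $\Ext^a(\mathcal F_j,\cE)$ is pure of weight $a$ for all $a$. It maps by zero to $\Ext^{a+1}(\mathcal F_{j+1},\cE)$, whose weights are at least $a+1$. So
\[
0\to\Ext^*(\mathcal F_{j+1},\cE)\to\Ext^*(\cC_j,\cE)\to\Ext^*(\mathcal F_j,\cE)\to0
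\]
is exact, and purity passes to $j+1$. This gives the resolution.

The map $\cC_j\to\mathcal F_{j+1}$ is zero on perverse cohomology. Hence no component of $\cC_j\to\cC_{j+1}$ is invertible, and the resolution is minimal.

By Theorem \ref{thm:iso} we have resolved $F_\lambda$ by the functors $\Hom(P_j,-)$, where $P_j$ corresponds to the part of $\cC_j$ that belongs to the split form. Balancing Tor and using minimality, we get $H_j(J)\simeq\Hom(P_j,J)$. Now apply Proposition \ref{p:match}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Let $\Pi=\pi\boxtimes\tau^\vee$. Enlarge it as in \S\ref{ss:reach} to a representation $\Pi^+$ of a split pair. Choose an irreducible representation $J$ of $\GSO(V^+)\times\SO(W^+)$ that contains $\Pi^+$. Let $\phi$ be its parameter.

The restriction of $J$ is the sum of $\Pi^+$ and its conjugate $\Pi^-$ by a similitude with negative multiplier. By Proposition \ref{p:red}(a) and (d),
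\[
H_j(J)\simeq H_j(\Pi).
\]
The image of $S_\phi$ in $S_{\varphi^+}$ is the kernel of the quotient of the labels of $\Pi^+$ and $\Pi^-$. The last plane that we added has opposite signs in these two representations. So this quotient is nontrivial on the element $-1$ of the last summand $D$. That element dies in $S_\varphi$, and therefore $S_\phi\to S_\varphi$ is surjective.

Apply the same sequence of constructions to $\Pi_\chi$. By \S\ref{ss:ggp}, Proposition \ref{p:red}(a) and Lemma \ref{l:label}, the label of $\Pi_\chi^+$ pulls back to $\cL_\phi$. By Proposition \ref{p:red}(c), the label of $J$ is then $\cL_\phi$ times the pullback of $\rho\chi_\varphi$. By Proposition \ref{p:red}(b) and smooth pullback, $N_j(\phi)$ is the pullback of $N_j(\varphi)$. Proposition \ref{p:res} now gives
\[
\dim H_j(\Pi)=\dim\Hom_{S_\phi}(\rho\chi_\varphi,N_j(\phi))=\dim\Hom_{S_\varphi}(\rho\chi_\varphi,N_j(\varphi)).
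\]
This proves Theorem \ref{thm:A}.

\section{The case of degree zero}\label{s:zero}

We prove Theorem \ref{thm:B}. The slice, the spaces $L_z\cap L_\lambda$ and $N_0$ are the same for $\varphi$ and $\phi$, so we may work with $\bG$.

By Proposition \ref{p:res}, the multiplicity space of $\IC(O,\rho)$ in $\cC_0$ is $\Ext^*(\cW,\IC(O,\rho))$ modulo composites with noninvertible morphisms of intersection complexes. By $(*)$ it vanishes unless $\rho=\cL_O$, and then it is spanned by $v_O$. So $N_0(\varphi)$ is either zero or the trivial character. With Theorem \ref{thm:A} and Proposition \ref{p:cont}, this proves the first assertion.

By $(*)$ and Lemma \ref{l:parity}, we also get a criterion. One has $N_0(\varphi)=0$ exactly when some morphism from $\cW$ to a shifted intersection complex with support larger than $\overline O$ is nonzero on the stalk at $y$.

(a) Suppose that $c$ takes the value $c(y)$ on a larger orbit $O'$. By semicontinuity, $\cW|_{\overline{O'}}$ is a shifted local system near $O$. Its canonical map to the intersection complex of that local system is nonzero at $y$. This map extends to $Y$ by Lemma \ref{l:parity}. So $N_0(\varphi)=0$.

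(b) On $\Sigma$, formula \eqref{e:gauss} describes $\cW$ by a family of quadratic forms $b_z$ on $L_\lambda$, with radicals $L_z\cap L_\lambda$. Put $r=\dim L_\lambda$ and $c=c(y)$. Let $\cE$ be a perverse intersection complex on $\Sigma$ with larger support, so that $\cE_y$ lies in negative degrees.

A morphism from $\cW$ to a shift of $\cE$ is a class in the cohomology of $\cE\boxtimes\C_{L_\lambda}$ with supports in $\Omega$. Its effect at $y$ is its image in
\[
H^*(\cE_y)\otimes H^{r-c}_{\Omega_y}(L_\lambda),
\]
which lies in degrees less than $r-c$. This image can be computed from the germ of the class at $(y,v)$, for any $v$ in the radical of $b_y$.

That germ belongs to the vanishing cycles of $\cE\boxtimes\C_{L_\lambda}$ for the function $b_z(v)$. These are perverse after the shift $[r]$, and are supported where $v\in L_z\cap L_\lambda$. Under the hypothesis of (b), this locus is smooth of dimension $c$ near $(y,v)$ for general $v$. So the stalk there lies in degree $r-c$ only. The morphism therefore vanishes at $y$, and $N_0(\varphi)\ne0$. This completes the proof of Theorem \ref{thm:B}.

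\begin{rem}
Suppose that $O$ is a divisor in $Y$, and let $c'$ be the value of $c$ on the open orbit. If $c(y)=c'$, then all $N_j(\varphi)$ vanish. If $c(y)>c'$, then $\dim N_0(\varphi)=1$ and $N_j(\varphi)=0$ for $j\geq2$. In that case $N_1(\varphi)$ is a line if the local system on the open orbit has trivial monodromy around $O$, and is zero otherwise.

For the trivial representation of $\UU(1,1)\times\UU(1)$ the family of forms is $zv^2$, which gives $\dim\Hom=1$ and $\Ext^1=0$. For that of $\SO(2,1)\times\SO(1,1)$ it is $zv_1v_2$, which gives $\dim\Hom=\dim\Ext^1=1$. Both agree with direct computation.
\end{rem}

\end{document}
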